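\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[T1]{fontenc}

\newcommand{\un}{\mathbf{1}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sR}{\mathcal{R}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\rD}{\mathrm{D}}
\newcommand{\rV}{\mathrm{V}}
\newcommand{\rat}{{\operatorname{rat}}}
\newcommand{\num}{{\operatorname{num}}}
\newcommand{\tnil}{{\operatorname{tnil}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\DM}{DM}
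\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\Vec}{\operatorname{\bf Vec}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\numberwithin{equation}{section}
\newtheorem*{Th}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rks}[thm]{Remarks}

\begin{document}
\title[Smash nilpotence and conjecture D]{Smash nilpotence and the standard conjecture D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Grothendieck's standard conjecture D, for all Weil cohomologies over $\bar\F_p$, is equivalent to Voevodsky's smash nilpotence conjecture over all fields of characteristic $p$. Over an arbitrary field, we show that Voevodsky's conjecture holds if and only if the endomorphisms of the unit in the universal rigid abelian category of Chow motives form a field.
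\end{abstract}
\maketitle

\section*{Introduction}

Voevodsky conjectured in \cite[Conj. 4.2]{voe} that a numerically trivial cycle $z$ with rational coefficients on a smooth projective variety $X$ is \emph{smash-nilpotent}: some external power $z^{\times n}$ is rationally equivalent to $0$ on $X^n$. This is known for algebraically trivial cycles \cite{voe,voi1}, for abelian threefolds \cite{ks} and for $1$-cycles on products of curves \cite{seb}. For abelian varieties over finite fields, it follows from \cite{kahn1} and from the case of the Tate conjecture recently announced in \cite{oai}.

The conjecture immediately implies the standard conjecture D: for every Weil cohomology, numerically trivial cycles are homologically trivial. The published arguments in the other direction that we know of add to the standard conjectures a strong hypothesis on Chow groups, such as the existence of mixed motives or of the Bloch--Beilinson filtration \cite[\S 4]{voe}, \cite[\S 11.5]{andre}.

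Barbieri-Viale and Kahn \cite{BVK} placed a third statement between these two. They constructed a rigid abelian $\otimes$-category $T(k)$ which receives the Chow motives over $k$ in a universal way. Writing $Z(T(k))$ for the endomorphism ring of its unit, they proved
\[\text{Voevodsky's conjecture}\ \Rightarrow\ Z(T(k))\text{ is a field}\ \Rightarrow\ \text{conjecture D}.\]
They could reverse the first arrow under the extra assumption that $T(k)$ detects the cycles which are not smash-nilpotent. We remove this assumption, and reverse the second arrow as well over $\bar\F_p$.

\begin{Th}
{\rm a)} For any field $k$, Voevodsky's conjecture holds over $k$ if and only if $Z(T(k))$ is a field. These conditions depend only on the characteristic of $k$.\\
{\rm b)} Voevodsky's conjecture holds over the fields of characteristic $p>0$ if and only if the standard conjecture D holds for all Weil cohomologies over $\bar\F_p$.
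\end{Th}

See Theorem \ref{main} for a more precise statement. In b), it is enough to consider Weil cohomologies which satisfy the weak and hard Lefschetz theorems, and the Tate conjecture plays no part. We do not know if b) has an analogue in characteristic $0$.

The difficulty is to get relations modulo rational equivalence out of a hypothesis on cohomology. Let $Y$ be smooth and projective, and let $M$ be the motive of the complement of two hyperplane sections, twisted by a Kummer character of large order. We realise $M$ as a summand in a limit of a family $\sM$ of much larger rank. Small tensor powers of $\sM$ have no endomorphisms other than combinations of permutations. On the other hand, conjecture D makes parallel transport on the determinant of $\sM$ algebraic. Comparing these two facts in the limit shows that $M$ is finite-dimensional in the sense of Kimura and O'Sullivan (Theorem \ref{twisted}). Next we let the two hyperplane sections collide. This removes the twist, and leaves a finite-dimensional complex of length three whose middle term contains $h(Y)$ (Theorem \ref{complex}). Over a finite field, Frobenius then isolates $h(Y)$ (Theorem \ref{finite}).

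Several ideas come from earlier work. Computing cycles on the total space of a linear system is Voisin's method \cite{voi2}; see also \cite{flv}. Transporting cycles by means of the standard conjectures is Andr\'e's deformation principle \cite[Th. 0.5]{andre1}. Ayoub used nearby cycles to reduce Schur-finiteness to the case of hypersurfaces \cite{ay07}. Bondarko applied the conservativity conjecture to exterior powers of motives built from generic hyperplane sections \cite{bo18}. Our use of Frobenius follows Katz and Messing \cite{km}. Finally, the passage from Schur-finiteness to abelian categories is due to O'Sullivan \cite{os}, and its meaning for the construction $T$ was worked out by Kahn \cite{kahn2}.

\section{Notation and terminology}

The words $\otimes$-category and $\otimes$-functor have the same meaning as in \cite{BVK}. We write $\Vec_K^\pm$ for finite-dimensional super vector spaces over a field $K$ of characteristic $0$. Chow motives over $k$ are contravariant and form the category $\sM_\rat(k)$; the Lefschetz motive is $\bL$. Over a smooth base, we use the relative Chow motives of \cite{dm}. We fix a prime $\ell$ different from the characteristic $p\ge0$, and write $H$ for geometric cohomology with coefficients in $\bar\Q_\ell$ and $\eu$ for the Euler characteristic.

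\begin{nota}
$\rV(k)$ is Voevodsky's conjecture over $k$, and $\rD_\ell(k)$ is conjecture D over $k$ for the single cohomology $H$.
\end{nota}

In Sections \ref{sD}--\ref{sR}, coefficients are extended from $\Q$ to $E=\bar\Q\subset\bar\Q_\ell$. This changes neither conjecture, nor the vanishing of a Schur functor on a motive. Under $\rD_\ell(k)$, homological motives form a semisimple abelian category \cite{jannsen}, on which $H$ is faithful and exact.

We write $\DM(S)$ for the triangulated category of motives over $S$ with coefficients in $E$. It has the six operations and, on constructible objects, an $\ell$-adic realisation \cite{ay14,cd}. For $f:X\to\Spec k$ and $A\in\DM(X)$, we set $h(X,A)=f_*A$ and $h_c(X,A)=f_!A$, and omit $A$ if $A=\un$. Chow motives form a full $\otimes$-subcategory of $\DM(k)$, with $\bL=\un(-1)[-2]$. We shall use three standard facts.
\begin{itemize}
\item Extension of the base field is conservative on constructible motives.
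\item For $k$ perfect, Chow motives are the heart of a weight structure on constructible motives. For $X$ smooth, $h_c(X)$ has weights $\le0$ and $h(X)$ has weights $\ge0$ \cite{bo14}.
\item The associated weight complex functor, with values in the bounded homotopy category of Chow motives, is a triangulated $\otimes$-functor extending the identity of Chow motives \cite[Cor. 4.5]{aoki}.
\end{itemize}

\section{Reminders on finiteness in $\otimes$-categories}

Let $\sC$ be a $\Q$-linear pseudo-abelian $\otimes$-category. An object is \emph{Schur-finite} if some Schur functor kills it. For $n\in\Z$, let $\Lambda_n^rA$ be the image on $A^{\otimes r}$ of the idempotent
\[a_r=\frac1{r!}\sum_{\sigma\in\mathfrak S_r}\sgn(\sigma)^{n+1}\sigma.\]
This is $\wedge^rA$ for $n$ even and the symmetric power for $n$ odd. We say that $A$ \emph{has parity $n$} if $\Lambda^r_nA=0$ for some $r$, and that $A$ is \emph{finite-dimensional} if it is a sum of objects of parities $0$ and $1$. A numerically trivial endomorphism of a finite-dimensional Chow motive is nilpotent \cite[Prop. 7.5]{kimura}.

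In the homotopy category $K^b(\sC)$, we have $\wedge^r(A[n])\simeq(\Lambda_n^rA)[nr]$, and Schur-finiteness is stable under shifts. The next lemma is a simple case of results of Guletski\u\i\ and Mazza \cite{gul,mazza}.

\begin{lemma}\label{ext}
Let $A\to B\to C\to A[1]$ be a distinguished triangle in $K^b(\sC)$. If $A$ and $C$ are Schur-finite (resp. have parity $n$), the same is true of $B$.
\end{lemma}

\begin{proof}
Represent the triangle by a termwise split exact sequence of complexes. For any Schur functor $S$, the complex $S(B)$ has a finite termwise split filtration with associated graded $S(A\oplus C)$. So it is contractible if $S(A\oplus C)$ is. Both properties are stable under direct sums \cite[\S 1]{de02}.
\end{proof}

\begin{lemma}[Cayley--Hamilton]\label{CH}
Let $A$ be an object of a rigid $\otimes$-category in which $\End(\un)=E$. Assume that $\dim A=m$ and $\wedge^{m+1}A=0$. Then any $f\in\End(A)$ is killed by a monic polynomial of degree $m$ whose roots $\alpha_i$ satisfy $\sum\alpha_i^a=\tr(f^a)$ for all $a\ge0$.
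\end{lemma}

\begin{proof}
Take $P(t)=\sum_{i=0}^m(-1)^i\tr(\wedge^if)t^{m-i}$. Compose $1\otimes f^{\otimes m}$ with the antisymmetriser of $A^{\otimes(m+1)}$, which is $0$, and take the partial trace over the last $m$ factors. The result is $\pm P(f)/(m+1)$. The second claim follows from Newton's identities.
\end{proof}

\begin{prop}\label{fibre}
Suppose that $\sC$ is essentially small and rigid, and that all its objects are Schur-finite. If a morphism $f$ is not $\otimes$-nilpotent, there is a $\otimes$-functor $\omega:\sC\to\Vec^\pm_K$, for some $K$, with $\omega(f)\ne0$.
\end{prop}

\begin{proof}
Let $I$ be a $\otimes$-ideal, maximal among those containing no $f^{\otimes a}$. As in commutative algebra, $\sC/I$ is integral: a tensor product of two nonzero morphisms is nonzero. By O'Sullivan \cite[\S 10]{os} (see also \cite[Th. 6.5]{BVK}), an essentially small, $\Q$-linear, integral, Schur-finite rigid $\otimes$-category has a faithful $\otimes$-functor to some $\Vec_K^\pm$.
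\end{proof}

\section{Complements on the standard conjecture D}\label{sD}

In this section $k$ is algebraically closed, and $S$ is a smooth connected quasi-projective $k$-variety with a point $s\in S(k)$.

\begin{lemma}\label{inv}
Let $\sX\to S$ be smooth and projective. There are a smooth projective $k$-variety $W$ and a morphism of relative Chow motives $\rho:h(W)_S\to h(\sX/S)$ such that the image of $H(\rho_s)$ is the space of monodromy invariants in $H(\sX_s)$. The Poincar\'e pairing is nondegenerate on this space.
\end{lemma}

\begin{proof}
Choose a projective alteration $\pi:\sX'\to\sX$ with $\sX'$ open in a smooth projective $W$ \cite{dj}. Let $\rho$ be the class of $\sX'$ in $W\times\sX$. Then $H(\rho_s)$ is the composition
\[H^i(W)\to H^i(\sX')\xrightarrow{\pi_*}H^i(\sX)\to H^i(\sX_s).\]
Since $\pi_*$ is onto, the first two maps have as image the part of weight $i$ of $H^i(\sX)$. The Leray spectral sequence degenerates by hard Lefschetz, so the last map is onto the invariants, which are pure of weight $i$. This proves the first claim. The second one follows from the semisimplicity of monodromy \cite[4.2.6]{hodge2}, \cite[3.4.13]{weil2}.
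\end{proof}

\begin{prop}\label{transport}
Assume $\rD_\ell(k)$. Let $\sN$ be a relative Chow motive over $S$ such that the lisse sheaf $H(\sN)$ is constant. Then there are a Chow motive $A$ over $k$ and morphisms $\delta:A_S\to\sN$ and $\epsilon:\sN\to A_S$ such that $H(\delta\epsilon)=1$.
\end{prop}

\begin{proof}
Take $A=\sN_s$. Lemma \ref{inv} gives a Chow motive $A'$ over $k$ and $\rho:A'_S\to\sN$ with $H(\rho_s)$ onto. By semisimplicity, $\rho_s$ has a section $\sigma$ modulo homological equivalence. Then $\delta=\rho\sigma_S$ satisfies $H(\delta_s)=1$. The same argument for $\sN^\vee$ gives $\epsilon$ with $H(\epsilon_s)=1$. So $H(\delta\epsilon)$ is the identity at $s$, hence everywhere.
\end{proof}

\begin{prop}\label{fields}
For any field $k'$, the conjecture $\rD_\ell(k')$ is equivalent to $\rD_\ell(k_0)$, where $k_0$ is the algebraic closure of the prime field. The same is true for $\rV$.
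\end{prop}

\begin{proof}
Field extensions preserve and reflect the rational, homological and numerical triviality of a cycle. So both conjectures descend to subfields. They also pass from $k'$ to its algebraic closure. Indeed, after a Frobenius twist, a variety and a cycle over $\bar k'$ are defined over a finite separable extension of $k'$, and may then be viewed over $k'$.

It remains to pass from $k=k_0$ to an algebraically closed extension $k'$. Let $z$ be a numerically trivial cycle of codimension $c$ on a smooth projective $k'$-variety of pure dimension $n$. Spread it out to a cycle $Z$ on a smooth projective family $\sX\to S$.

a) Assume $\rD_\ell(k)$, and suppose that $H(z)\ne0$. Then $H(Z_s)$ is a nonzero invariant class. In homological motives, let $I\subset h(\sX_s)$ be the image of the morphism $\rho_s$ of Lemma \ref{inv}. Then $Z_s$ is a nonzero morphism $\bL^c\to I$, hence has a retraction. Poincar\'e duality identifies $I$ with $I^\vee\otimes\bL^n$, so there is $y:\bL^{n-c}\to I$ with $\langle Z_s,y\rangle=1$. Lift $y$ to $h(W)$ and apply $\rho$. We get a cycle on $\sX$ whose intersection number with $Z$ is $1$ on the fibre at $s$, hence on all fibres. This is a contradiction, and $\rD_\ell(k')$ follows.

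b) Assume $\rV(k)$. By a), the class of $Z$ vanishes on the fibres. Let $\sX_1$ be the $a$-th fibre power of $\sX$ over $S$, with $a>2\dim S$, and let $Z_1$ be the product of the $a$ pull-backs of $Z$. The Leray filtration is multiplicative, so $Z_1$ has class $0$ in $H(\sX_1)$.

Choose a projective alteration $\pi:W-\bigcup D_i\to\sX_1$, with $W$ smooth projective and $\bigcup D_i$ a strict normal crossing divisor. Extend $\pi^*Z_1$ to a cycle $y$ on $W$. By weights, its class comes from $\bigoplus H(D_i)(-1)$. By semisimplicity, it comes from cycles on the $D_i$. Subtracting these, we may assume $H(y)=0$. Then $y$ is smash-nilpotent by $\rV(k)$, and so is $Z_1$, by restriction and push-forward. Pulling back from a power of $\sX_1$ to the corresponding power of the generic fibre, we find that $z$ is smash-nilpotent.
\end{proof}

\section{Kummer motives}

\subsection{Cleanness}
A character of finite order of $\pi_1(X)$ defines an invertible object of $\DM(X)$, which we call an \emph{Artin motive of rank one}. Let $N$ be invertible in $k$, with $\mu_N\subset k$. For a character $\theta:\mu_N\to E^*$ and a unit $f$ on $X$, we write $\kappa_\theta(f)$ for the one attached to $\theta$ and to the torsor of $N$-th roots of $f$. If $\lambda$ is the coordinate of $\G_m$ and $\theta\ne1$, then
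\begin{equation}\label{Gm}
h_c(\G_m,\kappa_\theta(\lambda))=0,
\end{equation}
because translations act trivially on $h_c(\G_m)$.

Let $\G_m$ act on a scheme $Z$, and let $a,\mathrm{pr}:\G_m\times Z\to Z$ be the action and the projection. Call $A\in\DM(Z)$ \emph{$\theta$-equivariant} if there is an isomorphism $a^*A\simeq\kappa_\theta(\lambda)\otimes\mathrm{pr}^*A$.

\begin{lemma}\label{fixed}
If $A$ is $\theta$-equivariant and $\theta\ne1$, then $A$ vanishes on the fixed locus.
\end{lemma}

\begin{proof}
Its restriction $B$ satisfies $\mathrm{pr}^*B\simeq\kappa_\theta(\lambda)\otimes\mathrm{pr}^*B$. Applying $\mathrm{pr}_!$ and \eqref{Gm}, we get $B[-1]\oplus B(-1)[-2]=0$.
\end{proof}

\begin{defn}\label{dclean}
Let $\sY$ be an $S$-scheme and $\sK$ an Artin motive of rank one on an open subset $\sY^\circ$. We say that $\sK$ is \emph{clean along} a closed subset $F\subset\sY-\sY^\circ$ if, \'etale locally along $F$, the data $(\sY,\sY^\circ,F,\sK)$ are pulled back by an \'etale $S$-morphism from data $(Z,Z^\circ,F_Z,\sK_Z)$ of the following kind. The group $\G_m$ acts on $Z$ over $S$, preserves $Z^\circ$ and fixes $F_Z$ pointwise, and $\sK_Z$ is $\theta$-equivariant for some $\theta\ne1$.
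\end{defn}

For example, suppose that $\sY-\sY^\circ$ is a relative strict normal crossing divisor and that $\sK$ is a product of Kummer motives. Then $\sK$ is clean along each component along which it is ramified: scale a local equation of this component.

\begin{lemma}\label{clean}
Suppose that $\sY$ is projective over $S$, that $f:\sY^\circ\to S$ is smooth, and that $\sY-\sY^\circ$ is a finite union of closed subsets along which $\sK$ is clean. Then $f_!\sK\simeq f_*\sK$, and this object is dualisable. If $S$ is the spectrum of a perfect field, it is a Chow motive.
\end{lemma}

\begin{proof}
Let $j:\sY^\circ\to\sY$ be the inclusion and let $A\in\DM(S)$. The functor $j_*$ commutes with smooth base change and with the tensor product by $\kappa_\theta(\lambda)$. So $j_*(\sK\otimes f^*A)$ is $\theta$-equivariant in each local model, and vanishes on the boundary by Lemma \ref{fixed}. Hence
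\[f_!\sK\otimes A\simeq f_!(\sK\otimes f^*A)\xrightarrow{\sim}f_*(\sK\otimes f^*A)=\underline{\Hom}(f_\sharp\sK^{-1},A).\]
This says that $f_\sharp\sK^{-1}$ is dualisable, with dual $f_!\sK\simeq f_*\sK$. Over a perfect field, this dual has both weights $\le0$ and weights $\ge0$.
\end{proof}

\subsection{Specialisation}

\begin{lemma}\label{spec}
Let $R$ be a discrete valuation ring, essentially smooth over $k$, and let $i$ and $j$ be the inclusions of its closed and generic points. Let $A,A'\in\DM(R)$ be dualisable, and assume that $i^*A$ and $i^*A'$ are Chow motives. Then any morphism $j^*A\to j^*A'$ extends to $R$. If $f:A\to A'$ satisfies $j^*f=0$, then $i^*f=0$.
\end{lemma}

\begin{proof}
By purity and dualisability, $i^!A'\simeq i^*A'\otimes\bL$. In the exact sequence
\begin{multline*}
\Hom(i^*A,i^*A'\otimes\bL)\to\Hom(A,A')\\
\to\Hom(j^*A,j^*A')\to\Hom(i^*A,i^*A'\otimes\bL[1])
\end{multline*}
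the last group vanishes, as it does for any two Chow motives. The composition of the first map with $i^*$ is induced by a morphism $\bL=i^!\un\to\un$. This morphism is $0$, since $CH^1$ of a point is $0$.
\end{proof}

\subsection{Deformation to the normal cone}\label{cone}
Let $Y$ be smooth and projective, and let $Y_0$ be a smooth divisor defined by a section $g_0$ of a line bundle $L$. Let $\sY$ be the blow-up of $Y\times\Spec k[u]$ along $Y_0\times\{0\}$. Its fibre at $u=0$ is $Y\cup P$, where $P$ is a $\bP^1$-bundle over $Y_0$. The intersection $\Sigma=Y\cap P$ is a copy of $Y_0$, and $P'=P-\Sigma$ is the total space of $L|_{Y_0}$. Trivialising $L$ locally, we have two charts:
\[\text{(I)}\quad g_0=uy,\qquad\qquad\text{(II)}\quad u=g_0z.\]
In chart (I), the fibre is $P'$, with tautological section $y$. Chart (II) contains the component $Y=\{z=0\}$, and $\Sigma=\{g_0=z=0\}$.

\section{A finite-dimensionality theorem}

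\subsection{Statement}
Let $k$ be algebraically closed. Let $Y$ be smooth, projective and connected of dimension $n\ge1$, and let $L$ be very ample on $Y$. Take two sections $g_0,g_\infty$ of $L$ whose divisors $Y_0,Y_\infty$ are smooth and meet transversally. Put $Y^\circ=Y-(Y_0\cup Y_\infty)$. For a prime $N\ne p$ and a nontrivial character $\chi$ of $\mu_N$, let
\[M=h_c(Y^\circ,\kappa_\chi(g_0/g_\infty)).\]
This is a Chow motive by Lemma \ref{clean}. As $h_c=h$ here and $Y^\circ$ is affine, $H(M)$ is concentrated in degree $n$. By tameness its dimension is $m=(-1)^n\eu(Y^\circ)$, which does not depend on $\chi$.

\begin{thm}\label{twisted}
There is an integer $N_0$, depending only on $p$, $n$ and the Chern numbers of $(Y,L)$, with the following property. If $\rD_\ell(k)$ holds and $N>N_0$, then $\Lambda_n^{m+1}M=0$.
\end{thm}

The proof takes up the rest of this section. We put $r=m+1$.

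\subsection{An auxiliary family}
Let $d\ne p$ be a prime, and let $\A$ be the affine space $H^0(Y,L^d)$. Let $U\subset\A$ be the open set of those $g$ for which $Y_0+Y_\infty+\operatorname{div}(g)$ is a reduced divisor with strict normal crossings. For $g\in U$, put
\[Y^\circ_g=Y^\circ-\{g=0\},\qquad b=(-1)^n\eu(Y_g^\circ).\]
The integer $b$ is a polynomial in $d$ with leading term $(L^n)d^n$, and its coefficients depend only on the Chern numbers. We fix $d>2r$ such that $b\ge r$, and set $N_0=\max(b,d,p)$. From now on $N>N_0$. Choose a nontrivial character $\psi$ of $\mu_d$, and put
\[\sK_g=\kappa_\chi(g_0/g_\infty)\otimes\kappa_\psi(g/g_\infty^d).\]
As for $M$, the cohomology of $h_c(Y_g^\circ,\sK_g)$ is concentrated in degree $n$, and has dimension $b$.

These motives form a relative Chow motive over $U$. To see this, let $X_g$ be the variety of triples $(x,w,[\alpha:\beta])$, with $x\in Y$, $w\in L_x$ and $[\alpha:\beta]\in\bP^1$, such that
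\[w^d=g(x),\qquad\alpha^Ng_\infty(x)=\beta^Ng_0(x).\]
By the Jacobian criterion, the $X_g$ form a smooth projective family $\sX\to U$ of relative dimension $n$. The group $\mu_N\times\mu_d$ acts on it, and over $Y_g^\circ$ the variety $X_g$ is the torsor defining $\sK_g$. The rest of $X_g$ is the union of three closed subsets:
\begin{itemize}
\item $\{w=0\}$, on which $\mu_d$ acts trivially;
\item $\{\alpha\beta=0\}$, on which $\mu_N$ acts trivially;
\item $\{g_0=g_\infty=0\}$, a product with $\bP^1$ on which $\mu_N$ acts through $\bP^1$.
\end{itemize}
So this boundary contributes nothing to the $(\chi,\psi)$-isotypic part of motives with compact supports or of Chow groups, even after a base change. We define $\sM$ as the $(\chi,\psi)$-isotypic summand of $h(\sX/U)$. Its fibre at $g$ is $h_c(Y^\circ_g,\sK_g)$.

\begin{lemma}\label{perm}
The space $\End(\sM^{\otimes r})$ is spanned by the permutations of the factors.
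\end{lemma}

\begin{proof}
For an Artin motive $\sK$ of rank one on a variety $B$, write $CH_*(B,\sK)$ for the corresponding isotypic part of the Chow groups of a trivialising Galois cover. These groups have localisation sequences and are invariant under affine bundles.

The space $\End(\sM^{\otimes r})$ is an isotypic part of $CH_e(\sX^{2r}_U)$, where $e=rn+\dim\A$. Removing the boundary does not change it. Extending cycles from $U$ to $\A$, we see that it is a quotient of $CH_e(B,\sK)$, where
\[B=\{(x_1,\dots,x_{2r},g)\in(Y^\circ)^{2r}\times\A\mid g(x_i)\ne0\text{ for all }i\}\]
and $\sK$ is the product of $\sK_g^{-1}$ in the first $r$ variables and of $\sK_g$ in the others.

Stratify $(Y^\circ)^{2r}$ according to the coincidences between the $x_i$. Let $\Delta$ be a stratum, with $\nu$ distinct points. Since $d>2r$, these points impose independent conditions on the sections of $L^d$. The values of $g/g_\infty^d$ at them therefore make $B_\Delta$ an affine bundle over $\Delta\times\G_m^\nu$. On it, $\sK$ is the pull-back of the product of an Artin motive on $\Delta$ and of the $\kappa_\psi(\lambda_a)^{e_a}$, $1\le a\le\nu$. Here $e_a$ is the number of indices $i>r$ at the $a$-th point, minus the number of indices $i\le r$ there.

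We have $|e_a|\le r<d$. Translations act trivially on the Chow groups of a product with $\G_m$, so $CH_*(B_\Delta,\sK)=0$ unless all $e_a$ vanish. If they do, then $\nu\le r$, and $\dim B_\Delta=\nu n+\dim\A$. So only the strata with $\nu=r$ contribute in dimension $e$. Such a stratum is dense in the graph of a permutation, and contributes only the multiples of this permutation.
\end{proof}

The rank one sheaf $\det H(\sM)$ has finite order. Indeed, by the local monodromy theorem some power of it is unramified in codimension $1$ on a projective space compactifying $U$, and hence is trivial. Let $\sR$ be the corresponding Artin motive on $U$. Proposition \ref{transport}, applied to $\Lambda^b_n\sM\otimes\sR^{-1}$, gives a Chow motive $A$ over $k$ and morphisms
\[\delta:A_U\otimes\sR\to\Lambda_n^b\sM\subset\sM^{\otimes b},\qquad\epsilon:\sM^{\otimes b}\to A_U\otimes\sR\]
with $\tr(\delta\epsilon)=\pm1$.

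Let $\phi\in\End(\sM^{\otimes r})$ be the partial trace of $\delta\epsilon$ over the last $b-r$ factors. We have $\phi=a_r\phi$ and $\tr\phi\ne0$. Lemma \ref{perm} now gives an identity modulo rational equivalence:
\begin{equation}\label{key}
\phi=c\,a_r,\qquad c\in E^*.
\end{equation}

\subsection{A limit of the family}
Choose $g'\in U(k)$. Let $s,v$ be indeterminates and let $R=k(s)[v]_{(v)}$. We consider the $R$-point of $\A$ given by
\[g=g_0^d+u^dg',\qquad u=sv^N.\]
The variable $s$ serves to record monodromy. Write $\kappa=\kappa_\chi(s)\in\DM(k(s))$.

\begin{lemma}\label{limit}
The generic point of $\Spec R$ maps to $U$. The pull-back of $\sM$ extends to a dualisable object $\bar\sM\in\DM(R)$ such that
\[i^*\bar\sM\simeq M_{k(s)}\oplus(M'_{k(s)}\otimes\kappa)\]
for some Chow motive $M'$ over $k$. The pull-back of $\sR$ extends to an Artin motive on $R$ with special fibre $\kappa^{b-m}$.
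\end{lemma}

\begin{proof}
Pull back the blow-up $\sY$ of \S\ref{cone} to $R$. Let $\sY_0,\sY_\infty,\sY_g$ be the closures of the divisors of $g_0,g_\infty,g$ in the generic fibre. In chart (I), their equations are
\[y=0,\qquad g_\infty=0,\qquad y^d+g'=0.\]
Along $P'$ they form a relative strict normal crossing divisor, because $g'\in U$ and $d\ne p$. In chart (II), $\sY_g$ is given by $1+z^dg'=0$. So among the three divisors only $\sY_\infty$ meets the component $Y$. Near $\Sigma$, the scheme is \'etale over $\{g_0z=sv^N\}\times\A^{n-1}$, and $g_\infty$ is either a unit or a coordinate of the second factor. Since $\sY_R$ is proper over a local ring, it follows that the generic point maps to $U$.

Let $\sY^\circ$ be the complement of $\Sigma\cup\sY_0\cup\sY_\infty\cup\sY_g$. It is smooth over $R$, and its special fibre is the disjoint union of $Y^\circ$ and of an open subset $P^\circ$ of $P'$. The motive $\sK_g$ extends to $\sY^\circ$, since in the two charts it is
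\[\kappa_\chi(sy/g_\infty)\otimes\kappa_\psi(y^d+g')\quad\text{and}\quad\kappa_\chi(g_0/g_\infty)\otimes\kappa_\psi(1+z^dg').\]
It is clean along each of the three divisors, by scaling a local equation. It is also clean along $\Sigma$, by the action $(g_0,z)\mapsto(\lambda g_0,\lambda^{-1}z)$, for which it is $\chi$-equivariant.

By Lemma \ref{clean}, its direct image with compact supports $\bar\sM$ is dualisable. The component $Y^\circ$ contributes $M$ to $i^*\bar\sM$. The component $P^\circ$ contributes $M'\otimes\kappa$, where
\[M'=h_c\bigl(P^\circ,\kappa_\chi(y/g_\infty)\otimes\kappa_\psi((y^d+g')/g_\infty^d)\bigr).\]
This last coefficient is ramified along every component of the normal crossing divisor $P-P^\circ$, so $M'$ is a Chow motive by Lemma \ref{clean}.

Finally, the realisation of $\bar\sM$ is lisse. So its determinant is unramified, and the special fibre of this determinant is $\det H(i^*\bar\sM)$. As $M$ and $M'$ come from the algebraically closed field $k$, this is the character $\kappa^{b-m}$.
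\end{proof}

\subsection{End of the proof}
By Lemmas \ref{spec} and \ref{limit}, the morphisms $\delta$ and $\epsilon$ extend over $R$, and \eqref{key} holds on the special fibre. There, we have
\[\delta:A\otimes\kappa^{b-m}\to(M\oplus M'\otimes\kappa)^{\otimes b}=\bigoplus_{a=0}^bB_a\otimes\kappa^{b-a},\]
where $B_a$ is the sum of the tensor products with $a$ factors $M$ and $b-a$ factors $M'$. Both $A$ and $B_a$ are Chow motives over $k$.

Chow groups do not change under the purely transcendental extension $k(s^{1/N})/k$. Thus $\mu_N$ acts trivially on the morphisms $A\to B_a$ over $k(s^{1/N})$. It follows that the $a$-th component of $\delta$ vanishes unless $\kappa^{m-a}$ is trivial. Since $N>b$, only the component $a=m$ remains.

Let $\pi$ be the projector of $M\oplus M'\otimes\kappa$ onto $M$. As $r>m$, we get $(\pi^{\otimes r}\otimes1)\delta=0$. Taking a partial trace and using \eqref{key}, we find
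\[c\,\pi^{\otimes r}a_r=\pi^{\otimes r}\phi=0.\]
So $\Lambda_n^rM$ vanishes over $k(s)$, hence over $k$. This proves Theorem \ref{twisted}.\qed

\section{Removing the twist}\label{sR}

\subsection{A finite-dimensional complex}
Let $k$ be perfect, and let $R$ be the henselisation of $k[u]$ at $u=0$, with generic point $\eta$ and closed point $\sigma$. We use the following results of Ayoub \cite[\S 10]{ay14}; see also \cite[Ch. 1]{preis}.

For any quasi-projective $R$-scheme $Z$, there is a triangulated \emph{unipotent nearby cycles} functor $\Upsilon:\DM(Z_\eta)\to\DM(Z_\sigma)$. It commutes with smooth inverse images and projective direct images, and $\Upsilon\un=\un$ for $Z=\Spec R$. Being of the form $i^*j_*(-\otimes\mathcal Log)$, it also commutes with the extension $\bar k/k$.

For $k$ algebraically closed, there is in addition a \emph{total nearby cycles} functor $\Psi$. It has the same compatibilities with inverse and direct images, satisfies $\Psi\un=\un$, and receives a morphism $\Upsilon\to\Psi$ respecting all this. For $Z=\Spec R$, the functor $\Psi$ is a $\otimes$-functor on constructible motives \cite[Th. 10.19]{ay14}.

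Applying these compatibilities to finite \'etale covers, we see that both functors commute with the tensor product by an Artin motive of rank one defined on $Z$.

\begin{thm}\label{complex}
Assume $\rD_\ell(k)$. Let $Y$ be smooth, projective and geometrically connected of dimension $n\ge1$, and let $L$ be very ample. Suppose that $\mu_N\subset k$ for some prime $N>N_0$. Let $g_0,g_1$ be sections of $L$ such that $Y_0=\{g_0=0\}$ and $B=\{g_0=g_1=0\}$ are smooth, of codimensions $1$ and $2$. Then there is a complex of Chow motives over $k$
\[C=\bigl[\,h(Y_0)\otimes\bL\to h(Y)\oplus(h(B)\otimes\bL)\to h(Y_0)\,\bigr],\]
placed in degrees $-1,0,1$, such that $\Lambda_n^{m+1}C$ is contractible. Here $m=(-1)^n(\eu(Y)+\eu(B)-2\eu(Y_0))$.
\end{thm}

\begin{proof}
Put $g_\infty=g_0+ug_1$ and $\sK=\kappa_\chi(g_0/g_\infty)$, and let $M=h_c(Y_\eta^\circ,\sK)$. By Proposition \ref{fields}, Theorem \ref{twisted} applies over an algebraic closure of the field of $\eta$. Hence $\Lambda_n^{m+1}M=0$.

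We compute $\Upsilon M$ on the model $\sY_R$ of \S\ref{cone}. In chart (I) we have $g_0/g_\infty=y/(y+g_1)$, and in chart (II) we have $g_\infty/g_0=1+zg_1$. So $\sK$ extends to the complement of the two horizontal divisors $y=0$ and $y+g_1=0$. These have relative normal crossings and do not meet the component $Y$, and $\sK$ is trivial on $Y$. Let $P^\circ$ be their complement in $P$, and put $P''=P^\circ-\Sigma$.

Let $\mathcal F$ be obtained by applying $\Upsilon$ to the extension by zero of $\sK$. It vanishes on the two horizontal divisors: $\sK$ is clean along them and $\Upsilon$ preserves $\theta$-equivariance, so Lemma \ref{fixed} applies. On $P''$, the model is smooth and $\mathcal F\simeq\sK$. On $Y$, we have $\mathcal F|_Y\simeq(\Upsilon\un)|_Y$. Put $Q=h(Y,(\Upsilon\un)|_Y)$. Localisation for the closed subset $Y$ of $Y\cup P$ gives a triangle
\begin{equation}\label{t1}
h_c(P'',\sK)\to\Upsilon M\to Q\xrightarrow{+1}.
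\end{equation}
For the constant coefficient, we have $h_c(P')=h(Y_0)\otimes\bL$, and $\Upsilon h(Y_\eta)=h(Y)$ because $Y_\eta$ has the smooth model $Y_R$. The same localisation gives
\begin{equation}\label{t2}
h(Y_0)\otimes\bL\to h(Y)\to Q\xrightarrow{+1}.
\end{equation}

Over $Y_0-B$, the function $y/(y+g_1)$ identifies $P^\circ$ with $(Y_0-B)\times\G_m$, which contributes $0$ to $h_c(P^\circ,\sK)$ by \eqref{Gm}. Over $B$, this function is $1$, and $P^\circ$ is an affine line bundle. So $h_c(P^\circ,\sK)=h(B)\otimes\bL$, and there is a third triangle
\begin{equation}\label{t3}
h_c(P'',\sK)\to h(B)\otimes\bL\to h(Y_0)\xrightarrow{+1}.
\end{equation}
By \eqref{t1}--\eqref{t3}, the weight complex of $\Upsilon M$ is represented by a complex $C$ with the stated terms.

Over $\bar k$, the same computation applies to $\Psi$. The morphism $\Upsilon\to\Psi$ is invertible on the first two terms of \eqref{t2}, hence on $Q$, hence on $M$ by \eqref{t1}. Thus
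\[\Lambda_n^{m+1}(\Upsilon M)_{\bar k}\simeq\Lambda_n^{m+1}\Psi(M_{\bar k})\simeq\Psi(\Lambda_n^{m+1}M_{\bar k})=0.\]
So $\Lambda_n^{m+1}\Upsilon M=0$, and we apply the weight complex functor.
\end{proof}

\begin{cor}\label{schur}
For any field $k$, the conjecture $\rD_\ell(k)$ implies that all Chow motives over $k$ are Schur-finite, and that $\sM_\tnil(k)\to T(k)$ is faithful. Here $\sM_\tnil(k)$ denotes motives modulo smash-nilpotence.
\end{cor}

\begin{proof}
For the first claim we may assume $k$ algebraically closed, by Proposition \ref{fields}. We argue by induction on $\dim Y$. In Theorem \ref{complex}, the objects $C$, $C^{-1}$ and $C^1$ are Schur-finite. The stupid truncation $C^{\ge0}$ fits in triangles
\begin{equation}\label{stupid}
C^{-1}\to C^{\ge0}\to C\xrightarrow{+1},\qquad C^{\ge0}\to C^0\to C^1\xrightarrow{+1}.
\end{equation}
So $C^0$ and its summand $h(Y)$ are Schur-finite by Lemma \ref{ext}. The second claim follows from Proposition \ref{fibre}, since any $\otimes$-functor to $\Vec_K^\pm$ factors through $T(k)$ \cite[Th. 5.1]{BVK}.
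\end{proof}

\subsection{Finite fields}
Every Chow motive over $\F_q$ has a Frobenius automorphism $F$, compatible with morphisms and tensor products. If $F$ is algebraic over $E$ on a motive $A$, then $A$ is the direct sum of generalised eigenspaces $A_\alpha$. A Weil number of weight $w$ is an algebraic number whose conjugates all have absolute value $q^{w/2}$.

We need a form of Deligne's gcd theorem \cite[4.5.1]{weil2}.

\begin{lemma}\label{gcd}
Let $Y$ be smooth, projective and geometrically connected of dimension $n\ge2$ over $\F_q$, with a Lefschetz pencil $(Y_t)$. For $Y_t$ smooth, put $\sV_t=H^{n-1}(Y_t)/H^{n-1}(Y)$. For any $\alpha\in E^*$, there is a closed point $t$ with $Y_t$ smooth such that $\alpha^{\deg t}$ is not an eigenvalue of Frobenius on $\sV_t$.
\end{lemma}

\begin{proof}
Suppose not. Then $\alpha$ is an $\ell$-adic unit. Twist the sheaf $\sV$ by the constant character defined by $\alpha^{-1}$. By Chebotarev's theorem, every element of the fundamental group then has a nonzero fixed vector.

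By hard Lefschetz, $\sV$ is isomorphic to the vanishing cohomology, on which the intersection form is nondegenerate \cite[\S 4.3]{weil2}. Choose a basis $\delta_1,\dots,\delta_e$ made of vanishing cycles. The Picard--Lefschetz formula gives geometric monodromy elements $\gamma_i:x\mapsto x+c_i\langle x,\delta_i\rangle\delta_i$ with $c_i\ne0$. Suppose that $\gamma_1\cdots\gamma_ex=x$. Then $\gamma_1^{-1}x-x$ is both a multiple of $\delta_1$ and a combination of $\delta_2,\dots,\delta_e$, so $\langle x,\delta_1\rangle=0$. Continuing, we find that $x$ is orthogonal to all $\delta_i$. Hence $x=0$, a contradiction.
\end{proof}

\begin{thm}\label{finite}
Assume $\rD_\ell(\bar\F_p)$, and let $Y$ be smooth and projective over $\F_q$. Then $F$ is algebraic on $h(Y)$. If $h(Y)_\alpha\ne0$, then $\alpha$ is a Weil number of some weight $w\in\Z$, and $h(Y)_\alpha$ has parity $w$.
\end{thm}

\begin{proof}
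The statement is insensitive to finite extensions of $\F_q$. For $n=\dim Y\le1$, it follows from the theorems of Weil and Kimura \cite[Th. 4.2]{kimura} on curves. We argue by induction on $n\ge2$. We may assume that $Y$ is geometrically connected, that a very ample linear system $|L|$ contains a Lefschetz pencil over $\F_q$ with base locus $B$, and that $\mu_N\subset\F_q$ for a prime $N>N_0$.

Let $t$ be a closed point with $Y_t$ smooth. Apply Theorem \ref{complex} over its residue field, with $Y_0=Y_t$. We get a complex $C$ on which $F_t=F^{\deg t}$ acts. By Lemma \ref{CH} applied to $C[n]$, there is a polynomial $P_t$ such that $P_t(F_t)$ is homotopic to $0$, and whose roots are determined by the traces of the powers of $F_t$.

These traces may be computed in cohomology. Thus the roots of $P_t$ are the eigenvalues of $F_t$ on a virtual representation, whose part of weight $w$ is, up to sign,
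\[[H^w(Y)]-[H^w(Y_t)]+[H^{w-2}(B)(-1)]-[H^{w-2}(Y_t)(-1)].\]
By weak Lefschetz, this is $0$ for $w\le n-2$ and $-[\sV_t]$ for $w=n-1$. By duality, it is $0$ for $w\ge n+2$ and $-[\sV_t(-1)]$ for $w=n+1$. Therefore:
\begin{equation}\label{roots}
\begin{gathered}
\text{a root of $P_t$ either has weight $n$,}\\
\text{or is an eigenvalue of $F_t$ on $\sV_t$ or on $\sV_t(-1)$.}
\end{gathered}
\end{equation}

By induction, $F_t$ is killed on $C^{\pm1}$ by polynomials $Q_{\pm1}$ whose roots are Weil numbers. On $C^0$, the endomorphism $P_t(F_t)$ is a sum of two morphisms, factoring through the two differentials. Hence $Q_{-1}P_tQ_1$ kills $F_t$ on $C^0$. So $F$ is algebraic on $h(Y)$, and its eigenvalues are Weil numbers.

Let $\alpha$ be one of them, of weight $w$. For any $t$ as above, $C$ is the direct sum of its generalised eigenspaces. Put $\beta=\alpha^{\deg t}$. Then $h(Y)_\alpha$ becomes a summand of $C^0_\beta$, and $C_\beta^{\pm1}$ has parity $w$ by induction.

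If $w=n$, the summand $C_\beta$ of $C$ also has parity $w$. Then $C_\beta^0$ has parity $w$, by Lemma \ref{ext} and the triangles \eqref{stupid} for $C_\beta$.

If $w\ne n$, we can choose $t$ such that $P_t(\beta)\ne0$. By \eqref{roots}, any $t$ will do if $|w-n|\ge2$. If $w=n-1$ or $n+1$, we apply Lemma \ref{gcd} to $\alpha$ or to $\alpha/q$ respectively. Now $P_t(F_t)$ is an automorphism of $C_\beta$ which is homotopic to $0$. So $C_\beta$ is contractible, and $C^0_\beta\simeq C_\beta^{-1}\oplus C_\beta^1$ has parity $w$.
\end{proof}

\section{Main theorem}

We return to rational coefficients. Weil cohomologies are $\Z$-graded, with coefficients in a field of characteristic $0$, as in \cite[Ch. 3]{andre}.

\begin{prop}\label{weil}
Assume $\rD_\ell(\bar\F_p)$. Then every $\otimes$-functor $\omega:\sM_\rat(\bar\F_p)\to\Vec_K^\pm$ comes from a Weil cohomology. This cohomology satisfies the weak and hard Lefschetz theorems and has the same Betti numbers as $H$.
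\end{prop}

\begin{proof}
In Theorem \ref{finite}, let $h^w(Y)$ be the sum of the $h(Y)_\alpha$ with $\alpha$ of weight $w$. Its projector is a polynomial in $F$ with rational coefficients. Every morphism is defined over some finite field, so it respects this decomposition. Tensor products respect it as well, by adding weights. We get a $\otimes$-grading of $\sM_\rat(\bar\F_p)$.

The motive $h^w(Y)$ has parity $w$, and its $\ell$-adic realisation is $H^w(Y)$. So $\omega(h^w(Y))$ is purely of parity $w$. Since $\omega$ preserves categorical dimensions, its dimension is that of $H^w(Y)$. Thus $\omega$ lifts to a $\otimes$-functor to graded vector spaces, which puts $h(Y)$ in degrees $[0,2\dim Y]$ and $\bL$ in degree $2$. This is a Weil cohomology \cite[4.2.5.1]{andre}.

Let $f$ be a morphism of Chow motives with $H(f)$ injective. Then $f$ has a retraction modulo numerical equivalence, by semisimplicity. As all motives are finite-dimensional, Kimura's nilpotence theorem shows that $f$ itself has a retraction. Dually, $f$ has a section if $H(f)$ is onto. Applied to restrictions and to Lefschetz operators, this transfers both Lefschetz theorems from $H$ to $\omega$.
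\end{proof}

\begin{thm}\label{main}
Let $k$ be a field, and let $k_0$ be the algebraic closure of its prime field. The following conditions are equivalent.
\begin{enumerate}
\item[(i)] Voevodsky's conjecture holds over $k$.
\item[(ii)] Voevodsky's conjecture holds over $k_0$.
\item[(iii)] $Z(T(k))$ is a field.
\item[(iv)] Every $\otimes$-functor $\sM_\rat(k)\to\Vec_K^\pm$, for every $K$, kills the numerically trivial cycles.
\end{enumerate}
If $k$ has characteristic $p>0$, they are also equivalent to each of the following.
\begin{enumerate}
\item[(v)] The standard conjecture D holds for all Weil cohomologies over $\bar\F_p$.
\item[(vi)] It holds for those which satisfy the weak and hard Lefschetz theorems and have the $\ell$-adic Betti numbers.
\end{enumerate}
\end{thm}

\begin{proof}
The equivalence of (i) and (ii) is Proposition \ref{fields}, and (i) $\Rightarrow$ (iii) is \cite[Prop. 8.5]{BVK}. Under (iii), $T(k)$ is the category of numerical motives \cite[Th. 8.1]{BVK}. Its universal property then gives (iv).

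Assume (iv). Applying it to $H$, we get $\rD_\ell(k)$. So all Chow motives are Schur-finite by Corollary \ref{schur}. By Proposition \ref{fibre}, a cycle which is not smash-nilpotent survives under some $\otimes$-functor to some $\Vec_K^\pm$. By (iv), it is not numerically trivial. This proves (i).

Now let $p>0$. A Weil cohomology kills smash-nilpotent cycles by the K\"unneth formula, so (ii) $\Rightarrow$ (v) $\Rightarrow$ (vi). Assume (vi). It applies to $H$, so $\rD_\ell(\bar\F_p)$ holds. By Proposition \ref{weil}, it then applies to every $\otimes$-functor $\sM_\rat(\bar\F_p)\to\Vec_K^\pm$. This is (iv) for the field $k_0$, which implies (ii) by what precedes.
\end{proof}

\section{Application to Chow groups over finite fields}

A single $\ell$-adic cohomology already gives the following. Conclusions of this type are usually drawn from the Tate conjecture together with finite-dimensionality \cite{kahn1,jannsen2}.

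\begin{cor}
Assume $\rD_\ell(\bar\F_p)$ for one prime $\ell\ne p$. Let $Y$ be smooth, projective and connected of dimension $n$ over $\bar\F_p$.\\
{\rm a)} The motive $h(Y)$ is finite-dimensional.\\
{\rm b)} For $2c\le n$, the $(n-2c)$-th power of an ample class induces an isomorphism $CH^c(Y)_\Q\to CH^{n-c}(Y)_\Q$.\\
{\rm c)} Rational and numerical equivalence agree for $1$-cycles on $Y$ with rational coefficients. They agree for all cycles if $n\le3$.
\end{cor}

\begin{proof}
a) is contained in Theorem \ref{finite}. By the proof of Proposition \ref{weil}, we have $CH^c(Y)_\Q=\Hom(\bL^c,h^{2c}(Y))$, and the Lefschetz operator $h^{2c}(Y)\otimes\bL^{n-2c}\to h^{2n-2c}(Y)$ is an isomorphism. This gives b). Coming from an isomorphism of motives, the map in b) matches the numerically trivial cycles on both sides. Taking $c=0,1$, we reduce c) to the case of divisors. A numerically trivial divisor over $\bar\F_p$ is torsion.
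\end{proof}

\begin{rks}
a) Theorem \ref{main} compares open conjectures and proves none of them.\\
b) In characteristic $0$, condition (iv) is conjecture D for all $\Z/2$-graded theories. To pass to $\Z$-graded ones, we would need a substitute for Frobenius in Theorem \ref{finite} and Proposition \ref{weil}. We have none.\\
c) We do not know whether $\rD_\ell(\bar\F_p)$ alone implies Voevodsky's conjecture. By Theorem \ref{main}, under this hypothesis Voevodsky's conjecture is equivalent to the assertion that all Weil cohomologies over $\bar\F_p$ define the same homological equivalence.
\end{rks}

\end{document}
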